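# Stable solutions have no boundary singularities, in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s\le 1$ and let $f$ be nonnegative, nondecreasing and convex. We prove that stable solutions of the Dirichlet problem for $(-\Delta)^su=f(u)$ in a bounded $C^1$ domain satisfy a universal $L^\infty$ bound in a fixed neighbourhood of the boundary. There is no restriction on the dimension, the domain need not be convex, and the constants are uniform as $s\to1$. Hence extremal solutions are never singular at the boundary, which is new also for the Laplacian. Combined with Xiao's interior estimate, this extends the solution of the fractional Brezis problem from convex domains to all smooth domains. We also show that extremal solutions, singular or not, converge in energy as $s\to1$.

## 1. Introduction

Let $n\ge2$ and $0<s\le1$, and let $\Omega\subset\mathbb R^n$ be bounded, open and connected. We write $d(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$, and $\nu$ for the inner unit normal. Consider
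$$
(-\Delta)^su=f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ in }\mathbb R^n\setminus\Omega. \tag{1.1}
$$
Throughout, $f\in C^1([0,\infty))$ is **nonnegative, nondecreasing and convex**.

Put $\mathcal E(v,w)=\int|\xi|^{2s}\hat v\,\overline{\hat w}\,d\xi$ and $\mathcal E(v)=\mathcal E(v,v)$. Let $H^s_0(\Omega)$ be the space of functions in $H^s(\mathbb R^n)$ that vanish a.e. outside $\Omega$. A *stable solution* is a bounded weak solution $0\le u\in H_0^s(\Omega)$ of (1.1) such that
$$
\int_\Omega f'(u)\varphi^2\le\mathcal E(\varphi)\qquad\text{for all }\varphi\in H^s_0(\Omega). \tag{1.2}
$$

Suppose in addition that
$$
\Omega\text{ is smooth},\qquad f(0)>0,\qquad f(t)/t\to\infty\ \text{ as }t\to\infty, \tag{1.3}
$$
and replace $f$ by $\lambda f$. There is then $\lambda_s^*\in(0,\infty)$ such that (1.1) has a minimal solution, which is bounded and stable, for $0<\lambda<\lambda_s^*$, and no bounded solution for $\lambda>\lambda_s^*$. As $\lambda\uparrow\lambda_s^*$, the minimal solutions increase to the *extremal solution* $u_s^*\in L^1(\Omega)$; see [BCMR, RS]. Brezis and Vázquez [BV, B] asked when $u_1^*$ is bounded and whether it always has finite energy. Ros-Oton and Serra [RS] began the study of these questions for $s<1$.

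### Previous results

**The Laplacian.** Cabré, Figalli, Ros-Oton and Serra [CFRS] proved that in $C^3$ domains $u_1^*$ has finite energy, and that it is bounded if $n\le9$. Erneta [E] extended their boundary estimates to $C^{1,1}$ domains.

For $n\ge10$ singularities do occur. Figalli and Franceschini [FF] developed an interior partial regularity theory for them. In convex domains, moving planes keep the singularities away from the boundary [GNN, FLN]. In nonconvex domains that method requires a Kelvin transform, and hence a growth restriction on $f$. Half-space Liouville theorems are available for pure powers [DFP]. To my knowledge, it was open for general $f$ whether singularities can reach the boundary of a nonconvex domain.

**The fractional Laplacian.** The relevant dimension condition is
$$
\frac{\Gamma(\frac n2)\Gamma(1+s)}{\Gamma(\frac{n-2s}2)}>\frac{\Gamma(\frac{n+2s}4)^2}{\Gamma(\frac{n-2s}4)^2}\quad\text{if }s<1,\qquad\qquad n\le9\quad\text{if }s=1. \tag{D}
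$$
It holds for $n\le7$ and all $s$, for $n=8$ and $s>0.282\ldots$, and for $n=9$ and $s>0.632\ldots$.

After work of Ros-Oton [R] and of Cabré and Sanz-Perela [CSP], Xiao [X] proved the interior Hölder estimate under (D). He showed that (D) is sharp for that estimate, and deduced that $u_s^*$ is bounded in *convex* domains. In general smooth domains, boundedness was known for $n<4s$, and for $n<10s$ when $ff''/(f')^2$ has a limit at infinity [RS]. Finite energy in every dimension was known in convex domains [RS].

### New results

**Theorem 1.** *Let $n\ge2$, let $\Omega$ be of class $C^1$, and let $s_0\in(0,1)$. There are $\delta_0,\gamma,C>0$, depending only on $\Omega$ and $s_0$, such that every stable solution of (1.1) with $s\in[s_0,1]$ satisfies*
$$
u+f(u)\le C\|u\|_{L^1(\Omega)},\qquad f'(u)\le C\qquad\text{in }\{x\in\Omega:\ d(x)<\delta_0\}, \tag{1.4}
$$
$$
\mathcal E(u)\le C\|u\|_{L^1(\Omega)}^2,\qquad \int_\Omega f(u)u^{1+\gamma}\le C\|u\|^{2+\gamma}_{L^1(\Omega)}. \tag{1.5}
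$$
*If $u\not\equiv0$, then also $\partial_{\nu(p)}u>0$ in $\Omega\cap B_{\delta_0}(p)$ for every $p\in\partial\Omega$.*

**Corollary 2.**

(a) *Assume (1.3). For all $n\ge2$ and $s\in(0,1]$, the extremal solution $u_s^*$ is bounded near $\partial\Omega$ and belongs to $H^s_0(\Omega)$.*

(b) *Assume (D). In every bounded $C^1$ domain, stable solutions satisfy $\|u\|_{L^\infty}\le C(\Omega,s)\|u\|_{L^1}$. In particular, under (1.3), $u_s^*$ is bounded.*

**Theorem 3.** *Assume (1.3). In every dimension $n\ge 2$, as $s\uparrow1$,*
$$
\lambda_s^*\to\lambda_1^*\qquad\text{and}\qquad\|u_s^*-u_1^*\|_{H^s(\mathbb R^n)}\to0 .
$$

The interior Hölder estimates of [CFRS] and [X] are used only in Corollary 2(b).

### Method

One step in the proof of Theorem 1 resembles an idea of Foghem [F], developed for equations with prescribed data. One works with estimates that are uniform up to the local limit. One then upgrades closeness of two solutions in a Lebesgue norm to closeness in energy, by testing the equation with their difference.

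His argument needs a monotone operator and a convergence hypothesis on the data. Here $f(u)$ is not controlled a priori. We show that stability supplies a substitute, by forcing $f$ to be quantitatively superlinear on the large values of $u$ (Lemma 6). This gives a one-sided analogue of the upgrade, and with it an exact comparison principle (Lemma 7). Theorem 3 uses Foghem's argument directly.

We then compare $u$ with its reflections across planes that are nearly parallel to the boundary. In a nonconvex domain the reflected cap has to be cut off, which creates an error. We bound this error in terms of the set where $u$ fails to be monotone (Proposition 10). Iterating over scales, the weight of that set decays faster than any power of the distance to the boundary. By the weak Harnack inequality, the set is then empty near the boundary.

## 2. Preliminaries

Fix $s_0\le s\le1$. *Universal* constants depend only on $n$ and $s_0$. In Sections 2–4, constants are universal unless stated otherwise. We write $A=(-\Delta)^s$, let $u$ be a stable solution, and put $V=f'(u)\ge0$. The class of triples $(u,f,\Omega)$ is invariant under rigid motions, dilations, and multiplication of $u$ by positive constants.

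For $s<1$,
$$
\mathcal E(v,w)=\tfrac12\iint(v(x)-v(y))(w(x)-w(y))K(x-y)\,dx\,dy,
$$
where $K(x)=c_{n,s}|x|^{-n-2s}$ and $c_{n,s}\asymp1-s$. For $s=1$ we set $K=0$ in all later formulas. We use the Sobolev inequality $\|v\|_{L^q}\le C\|v\|_{H^s}$ with $q=2n/(n-s_0)>2$. By Fourier transform,
$$
\|A\varphi+\Delta\varphi\|_{C^1(\mathbb R^n)}\le C_\varphi(1-s)\qquad\text{for }\varphi\in C_c^\infty(\mathbb R^n). \tag{2.1}
$$

**Averages.** Put
$$
T(v;x,r)=r^{-n}\int_{B_r(x)}|v|+(1-s)r^{2s}\int_{|y-x|>r}\frac{|v(y)|\,dy}{|y-x|^{n+2s}},\qquad T(v)=T(v;0,1).
$$
If $B_\rho(y)\subset B_r(x)$, then $T(v;y,\rho)\le C(r/\rho)^nT(v;x,r)$.

Let $B_r(x)\subset\Omega$. Since $Au\ge0$, for $\rho<r$ the value $u(x)$ dominates the integral of $u(x+\cdot)$ against the Poisson kernel
$$
c_n\sin(\pi s)\,\rho^{2s}(|y|^2-\rho^2)^{-s}|y|^{-n}1_{\{|y|>\rho\}}.
$$
Averaging over $\rho\in(0,r)$ gives $T(u;x,r)\le Cu(x)$. For $s=1$ this is the mean value inequality. We obtain the weak Harnack inequality
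$$
T(u;x,r)\le C\inf_{B_r(x)}u\qquad\text{if }B_{3r}(x)\subset\Omega. \tag{2.2}
$$

Define the continuous function
$$
m(x)=T(u;x,d(x)/4),\qquad x\in\Omega.
$$
By (2.2),
$$
m(x)\le C\inf_{B_{d(x)/4}(x)}u,\qquad m(y)\asymp m(x)\ \text{ if }|x-y|\le d(x)/8. \tag{2.3}
$$
Thus values of $m$ can be compared along Harnack chains.

Testing (1.1) and (1.2) with cutoffs gives, for every constant $k$,
$$
\int_{B_{3/4}}f(u)\le CT(u-k)\ \text{ if }B_1\subset\Omega,\qquad \frac1{|B_r|}\int_{B_r(x)}V\le C_1r^{-2s}\ \text{ if }B_{2r}(x)\subset\Omega. \tag{2.4}
$$

**Cutoffs.** For $z\in H^s(\mathbb R^n)+\mathbb R$ and $\eta\in C_c^\infty$, let
$$
\mathcal C(z,\eta)=\tfrac12\iint z(x)z(y)(\eta(x)-\eta(y))^2K(x-y)\,dx\,dy
$$
if $s<1$, and $\mathcal C(z,\eta)=\int z^2|\nabla\eta|^2$ if $s=1$. Direct computation gives
$$
\mathcal E(z\eta)=\mathcal E(z,z\eta^2)+\mathcal C(z,\eta),\qquad \mathcal E(z_+\eta)\le\mathcal E(z,z_+\eta^2)+\mathcal C(z_+,\eta). \tag{2.5}
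$$
If $R\le1$, $\operatorname{supp}\eta\subset B_{R-\delta}$, $0\le\eta\le1$ and $|\nabla\eta|\le C/\delta$, then
$$
|\mathcal C(z,\eta)|\le C\delta^{-n-2}\int_{B_R}\big(z^2+T(z)|z|\big). \tag{2.6}
$$

**Linear regularity.** Let $\Phi$ be the radial fundamental solution of $A$, normalized to vanish on the unit sphere. It satisfies $|\nabla\Phi(x)|\le C|x|^{2s-n-1}$. We use two standard facts, both uniform in $s\in[s_0,1]$.

- Convolution with $\Phi$ locally gains $s_0$ derivatives in Hölder spaces of noninteger order.
- If $Ah=0$ in $B_{1/2}$, then $h$ is smooth there and $\|h\|_{C^2(B_{1/4})}\le CT(h)$.

By bootstrapping, $u\in C^1(\Omega)\cap H^{1+s}_{\rm loc}(\Omega)$. Moreover, for a universal $\alpha>0$,
$$
T(u)+\sup_{B_1}(u+f(u)+V)\le L,\ \ B_1\subset\Omega\quad\Longrightarrow\quad\|u\|_{C^{1,\alpha}(B_{1/2})}\le C(L). \tag{2.7}
$$

## 3. Interior estimates in every dimension

Energy estimates like the next one appear in [CFRS] for $s=1$, in [CSP] for $s=1/2$, and in [X]. We give a short proof that is valid in every dimension and uniform in $s$. Testing stability with a dilation derivative follows [CFRS].

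**Lemma 4.** *Let $B_1\subset\Omega$ and $k\ge0$. For a fixed cutoff $\chi_0$ equal to $1$ on $B_{1/2}$,*
$$
\int_{B_{1/2}}f(u)(u-k)_++\|\chi_0(u-k)\|_{H^s}^2\le CT(u-k)^2 .
$$
*In particular, for $|h|\le1/4$,*
$$
\|u\|_{L^q(B_{1/2})}\le CT(u),\qquad\|u(\cdot+h)-u\|_{L^2(B_{1/4})}\le C|h|^{s_0}T(u). \tag{3.1}
$$

*Proof.* Put
$$
v=u-k,\qquad \tau=T(v),\qquad G=\int_k^{k+v_+}f(t)\,dt,\qquad \Theta(r)=\int_{B_r}(G+v^2).
$$
Fix $\frac12\le r<R\le\frac34$. Let $\delta=(R-r)/4$ and $\Xi=\Theta(R)+\tau^2$. Take standard cutoffs $\eta\in C_c^\infty(B_{r+\delta})$ and $\chi\in C_c^\infty(B_{r+3\delta})$, equal to $1$ on $B_r$ and $B_{r+2\delta}$ respectively. In this proof, $\lesssim$ allows a factor $C\delta^{-C}$.

*Step 1.* Stability and (2.5) give
$$
\int Vv_+^2\chi^2\le\int f(u)v_+\chi^2+\mathcal C(v_+,\chi).
$$
Since $f$ lies above its tangent at $u$, we have $2f(u)v_+\le2G+Vv_+^2$. Therefore
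$$
\int f(u)v_+\chi^2\le2\int G\chi^2+\mathcal C(v_+,\chi).
$$
By (2.5) and (2.6),
$$
\int f(u)v_+\chi^2+\|\chi v\|_{H^s}^2\lesssim\Xi. \tag{3.2}
$$

*Step 2.* We claim that every $z\in H^s(\mathbb R^n)$ satisfies
$$
\mathcal E(z_+\eta)\le\mathcal E(z,z_+\eta^2)+C\delta^{-2}\|z\|_{H^{s-1}}^2. \tag{3.3}
$$
For $s=1$ this follows from (2.5). For $s<1$, let $Z(x,y)$ be the Caffarelli–Silvestre extension of $z$ [CS]. Put
$$
d\varpi=\kappa_sy^{1-2s}\,dx\,dy,\qquad \kappa_s=2^{2s-1}\frac{\Gamma(s)}{\Gamma(1-s)},\qquad \tilde\eta=\eta(x)(1-y)_+ .
$$
The extension minimizes energy among functions with the same trace. Hence
$$
\mathcal E(z_+\eta)\le\int|\nabla(Z_+\tilde\eta)|^2d\varpi=\mathcal E(z,z_+\eta^2)+\int Z_+^2|\nabla\tilde\eta|^2d\varpi .
$$
We have $\hat Z(\xi,y)=\hat z(\xi)\theta(|\xi|y)$, where $0\le\theta\le1$ and $\kappa_s\int_0^\infty y^{1-2s}(\theta^2+\theta'^2)\,dy=1$. Since $\kappa_s\le C(1-s)$,
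$$
\kappa_s\int_0^1y^{1-2s}\theta(|\xi|y)^2\,dy\le\min\{C,|\xi|^{2s-2}\}.
$$
This proves (3.3).

*Step 3.* There is a universal $0\le\phi\in C_c^\infty(\mathbb R^n)$ with $A\phi\le-1$ in $B_1$. Indeed, take a nonnegative test function equal to $|x|^2$ on $B_1$. By (2.1), its image under $A$ is at most $-2n+C(1-s)$ there. Now add a large multiple of a nonnegative bump supported outside $\overline B_1$, whose image under $A$ is at most $-c(1-s)$ in $B_1$.

In $B_{r+\delta}$ we have $A(\chi v)=f(u)+H$, where
$$
H(x)=\int(1-\chi(y))v(y)K(x-y)\,dy,\qquad |H|+|\nabla H|\lesssim\tau .
$$
For $p\in\{\pm2\sqrt n\,e_i:1\le i\le n\}$, let $v_p=(p-x)\cdot\nabla(\chi v)$. In $B_{r+\delta}$,
$$
Av_p=(p-x)\cdot\nabla A(\chi v)-2sA(\chi v)\le Vv_p-2sf(u)+\mu
$$
for a constant $0\le\mu\lesssim\tau$. So $z=v_p+\mu\phi$ satisfies $Az\le Vz-2sf(u)$ there. Stability, (3.3) and (3.2) give
$$
2s\int f(u)(v_p)_+\eta^2\le C\delta^{-2}\|z\|_{H^{s-1}}^2\lesssim\Xi .
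$$
Since $\max_pv_p\ge|\nabla u|$ on $\operatorname{supp}\eta$, it follows that $\|\nabla(G\eta^2)\|_{L^1}\lesssim\Xi$.

*Step 4.* The Sobolev inequalities now give $\|G\eta^2\|_{L^{n/(n-1)}}+\|\chi v\|_{L^q}^2\lesssim\Xi$. On the other hand $G\le f(u)|v|$, so Cauchy–Schwarz and (2.4) give
$$
\|G\eta^2\|_{L^{1/2}}+\|\chi v\|_{L^1}^2\le C\tau^2 .
$$
By Hölder's inequality, $\Theta(r)\lesssim\Xi^{\vartheta}\tau^{2-2\vartheta}$ for a universal $\vartheta<1$. Thus
$$
\Theta(r)\le\tfrac12\Theta(R)+C(R-r)^{-C}\tau^2 .
$$
The standard iteration over radii gives $\Theta(5/8)\le C\tau^2$. Conclude by (3.2) with $r=1/2$ and $R=5/8$. ∎

The next lemma is in the spirit of the $\varepsilon$-regularity theorem of [FF].

**Lemma 5.** *For every $L\geq 1$ there is $D=D(L,n,s_0)$ with the following property. If $B_1\subset\Omega$, $T(u)\le1$ and $V(0)\le L$, then $u(0)\le D$.*

*Proof.* Constants may depend on $L$. Suppose $u(0)>D$. Then $f'\le L$ on $[0,D]$. Since $f(0)\le C$ by (2.4), we have $f(t)\le C(1+t)$ on $[0,D]$.

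Let $\beta=s_0/4$ and write $u=h+\Phi*(f(u)1_{B_{1/2}})$. For $r\le1/2$, set
$$
\mu(r)=r^{2s-n}\int_{B_r}f(u),\qquad k_r=h(0)+\int_{B_{1/2}}\Phi(\max\{r,|y|\})f(u(y))\,dy .
$$
With $\rho=\max\{r,|y|\}$,
$$
T\big(\Phi(\cdot-y)-\Phi(\rho);0,r\big)\le C\rho^{2s-n}(r/\rho)^{2\beta}.
$$
To check this, scale to $\rho=1$. Use $|\Phi(x)|\le C|x|^{s_0-n}$ for $|x|\le1$ and $|\Phi(x)|\le C\log|x|$ for $|x|\ge1$. When $|y|=1$, use also $|\Phi(x-y)|\le C|x|$ for $|x|\le1/2$. The same bounds on $\Phi$ give $T(h)\le C$. As $Ah=0$ in $B_{1/2}$, we get $T(h-h(0);0,r)\le Cr^{2\beta}$.

Assume that, for some $S\ge1$,
$$
\mu(\rho)\le S\rho^\beta\qquad\text{for all }\rho\in[r,1/2]. \tag{3.4}
$$
Summing over dyadic annuli, and using the bound on $\nabla\Phi$ for $k_r$, we obtain
$$
T(u-k_r;0,r)\le CSr^\beta,\qquad|k_r|\le C+C\int_r^{1/2}\mu(\rho)\frac{d\rho}\rho\le C_2S .
$$
Take $D=(C_2+1)S$ and $k=(k_r)_+$. Then $|u-k|\le|u-k_r|$, and $u-k\ge S$ on $\{u>D\}$. Split $B_{r/2}$ into $\{u\le D\}$ and $\{u>D\}$, and apply Lemma 4 at scale $r$ to the second part. This gives
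$$
\mu(r/2)\le CSr^{2s}+CS^{-1}(Sr^\beta)^2\le CSr^{2\beta}.
$$
The right side is at most $S(r/2)^\beta$ if $r\le r_1$, where $r_1$ does not depend on $S$.

By (2.4) we can fix $S$ so that (3.4) holds with $r=r_1/2$. By induction it then holds for every $r>0$. Hence $u(0)=\lim_{r\to0}k_r\le C_2S<D$, a contradiction. ∎

**Lemma 6 (forced superlinearity).** *There is a universal $c_0\in(0,\frac12]$ such that, if $B_4\subset\Omega$ and $T(u)\le1$, then*
$$
f(u)\le C+\tfrac12V+(1-c_0)uV\qquad\text{in }B_{1/2}.
$$

*Proof.* Let $x\in B_{1/2}$ and $t=u(x)$. We claim that, for a large universal $D\geq 1$,
$$
t\ge D\quad\Longrightarrow\quad f'(t/D)\le\tfrac12f'(t).
$$
Suppose this fails. Then $f'(t)>0$. Put $r=\min\{\frac12,(2C_1/f'(t))^{1/(2s)}\}$.

If $r=\frac12$, then $T(u;x,r)\le C\le Ct/D$. Otherwise (2.4) gives a point of $B_r(x)$ at which $V\le\frac12f'(t)$. At that point $u<t/D$, so again $T(u;x,r)\le Ct/D$ by (2.2).

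In both cases $r^{2s}V(x)\le2C_1$. Lemma 5, rescaled, gives $t\le Ct/D$. This is false for large $D$, which proves the claim.

Set $c_0=1/(2D)$. If $t\ge D$, integrating $f'$ over $[0,t/D]$ and $[t/D,t]$ gives
$$
f(t)\le f(0)+(1-c_0)tf'(t).
$$
If $t<D$, use $f(t)\le f(0)+tf'(t)$ and $c_0t\le\frac12$. Finally, $f(0)\le C$ by (2.4). ∎

**Lemma 7 (from approximate to exact comparison).** *For every $a\in(0,1]$ there is $\varepsilon=\varepsilon(a,n,s_0)>0$ with the following property. Let $B_4\subset\Omega$ and $T(u)\le1$. Let $0\le v\in H^s(\mathbb R^n)\cap L^\infty$ solve $Av=f(v)$ in $B_{1/2}$, and put $w=v-u$. Then*
$$
\int_{B_{1/2}}(a-w)_+\le\varepsilon\quad\Longrightarrow\quad w\ge a/2\ \text{ in }B_{1/4}.
$$

*Proof.* Constants may depend on $a$. We have $(a-w)_+\le1+u$. By (3.1) and interpolation,
$$
\varepsilon_1:=\|(a-w)_+\|_{L^2(B_{1/2})}\le C\varepsilon^{c}.
$$
We may assume $0<\varepsilon_1\le1$.

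For $0<\sigma\le\beta\le1$, put $g=\beta+\sigma u$ and $\zeta=(g-w)_+$. In $B_{1/2}$, Lemma 6 gives $Ag\le C+(1-c_0)Vg$, and convexity gives $Aw\ge Vw$. Also $\zeta\le1+2u$, so $T(\zeta)\le C$. Let $\eta$ be as in (2.6), with $R\le\frac12$. Testing with $\zeta\eta^2$ and using (2.5), we find
$$
\mathcal E(\zeta\eta)+c_0\int Vg\zeta\eta^2\le\int V\zeta^2\eta^2+\mathcal R,\qquad\mathcal R=C\delta^{-n-2}\int_{B_R}(\zeta+\zeta^2).
$$
Stability implies $c_0\int Vg\zeta\eta^2\le\mathcal R$.

We have $\zeta\le g+u\le 2g/\sigma$. We also have $\zeta\le g+w_-$, which gives $\zeta^2\le2g\zeta+w_-^2$. Using each of these to bound $\int V\zeta^2\eta^2$, we obtain
$$
\mathcal E(\zeta\eta)\le C\min\Big\{\frac{\mathcal R}\sigma,\ \mathcal R+\int Vw_-^2\eta^2\Big\}. \tag{3.5}
$$

*Step 1: smallness in energy.* Take $\beta=\sigma=\sqrt{\varepsilon_1}$, $R=\frac12$, and $\eta=1$ on $B_{3/8}$. Then
$$
w_-\le\zeta\le(a-w)_++(g-a)_+,\qquad (g-a)_+\le\min\{g,g^2/a\}.
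$$
Hence $\mathcal R\le C\varepsilon_1$. By stability and (3.5),
$$
\varepsilon_2:=\int_{B_{3/8}}Vw_-^2\le\mathcal E(\zeta\eta)\le C\sqrt{\varepsilon_1}.
$$

*Step 2: De Giorgi iteration.* Let $\sigma\in(0,a]$ be a new parameter, and put
$$
\zeta_j=\big((\tfrac12+2^{-j-1})(a+\sigma u)-w\big)_+,\qquad R_j=\tfrac14+2^{-j-3},\qquad I_j=\int_{B_{R_j}}\zeta_j^2 .
$$
On $\{\zeta_{j+1}>0\}$ we have $\zeta_j\ge2^{-j-2}a$. Thus the measure of this set in $B_{R_j}$, and the integral of $\zeta_{j+1}+\zeta_{j+1}^2$ over $B_{R_j}$, are both at most $C4^jI_j$. Apply (3.5) to $\zeta_{j+1}$ and use the Sobolev and Hölder inequalities. With $\kappa=1-2/q$,
$$
I_{j+1}\le C_3P^jI_j^\kappa\min\{I_j/\sigma,\ I_j+\varepsilon_2\},\qquad I_0\le2\varepsilon_1^2+C\sigma^2,
$$
where $C_3,P\ge1$ do not depend on $\sigma$ or $\varepsilon$.

Define $\vartheta$ and $\iota$ by $P\vartheta^\kappa=\frac12$ and $2C_3\iota^\kappa=\vartheta$. Fix $\sigma$ so that $C\sigma^2\le\iota/2$. Then take $\varepsilon$ so small that $I_0\le\iota$, and that $\varepsilon_2\le\iota\vartheta^j$ for the finitely many $j\geq 0$ with $2^{-j}>\sigma$.

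If $I_j\le\iota\vartheta^j$, then
$$
I_{j+1}\le2^{-j-1}\vartheta\min\{I_j/\sigma,\ I_j+\varepsilon_2\}\le\iota\vartheta^{j+1}.
$$
Here we used the first entry of the minimum when $2^{-j}\le\sigma$, and the second otherwise. So $I_j\to0$, which proves the lemma. ∎

## 4. Reflection near a flat boundary

**Lemma 8 (a barrier).** *There is a universal $\psi\in C_c^\infty(\mathbb R^{n-1}\times\mathbb R)$, odd in the last variable $t$ and nonnegative for $t>0$, such that*

- *$A\psi\le0$ in $\{0<t<5\}$;*
- *$\psi\ge t$ and $A\psi\le-t$ in $\{|x'|<\frac12,\ 0<t<5\}$.*

*Proof.* Let $\Psi$ be smooth and convex, zero on $(-\infty,0]$ and positive on $(0,\infty)$. Let $\chi\in C_c^\infty(-6,6)$ be even, nonnegative, and equal to $1$ on $[-5,5]$. Put
$$
\varrho=1+nt^2-|x'|^2,\qquad \psi_1=t\Psi(\varrho)\chi(t).
$$
For $0<t<5$,
$$
\Delta\psi_1=t\big(\Psi''(\varrho)|\nabla\varrho|^2+(4n+2)\Psi'(\varrho)\big).
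$$
This is nonnegative, and it is at least $ct$ when $|x'|<\frac12$. By (2.1) and oddness, $A\psi_1\le-\Delta\psi_1+C(1-s)t$ for $t>0$.

Let $\varphi$ be an odd test function that is nonnegative in $\{t>0\}$. At a point $x\in\{t>0\}\setminus\operatorname{supp}\varphi$, with mirror image $\bar x$,
$$
A\varphi(x)=-\int_{\{t>0\}}\varphi(y)\big(K(x-y)-K(\bar x-y)\big)\,dy\le0 .
$$
This applies to $\psi_1$ off its support. It also applies to a nonzero function $\psi_2$ of the same kind supported in $\{6<|t|<7\}$. For $\psi_2$ the formula gives $A\psi_2\le-c(1-s)t$ on $\operatorname{supp}\psi_1\cap\{0<t<5\}$. Take $\psi=C(\psi_1+C'\psi_2)$ with $C'$ and $C$ large. ∎

Let $M\ge M_0$, where $M_0$ is a large universal constant. We call $\Omega$ *$M$-flat* if it coincides in $B_{10M}$ with $\{x_n>\varphi(x')\}$, where $\varphi(0)=0$ and $\operatorname{Lip}\varphi\le1/(100M)$. Then $|x_n|\le\frac1{10}$ on $\partial\Omega\cap B_{10M}$, and the Harnack chains used below have universal length.

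Suppose $\Omega$ is $M$-flat. For $\ell\in[\frac12,4]$, write
$$
t=\ell-x_n,\qquad x^\ell=x+2te_n,\qquad w_\ell(x)=u(x^\ell)-u(x),\qquad\Sigma_\ell=\{x_n<\ell\}.
$$
Let $Y\subset B_M$ be a set of points with $1\le d<2$, containing at most one point from each cube of a unit grid. Every $y\in Y$ satisfies $0.9\le y_n\le2.1$. Define
$$
b(x)=a\sum_{y\in Y}m(y)\,\psi(x'-y',t). \tag{4.1}
$$
The supports of the terms lie in $B_{2M}$ and have bounded overlap.

If $x\notin\Omega$ lies in the support of the term indexed by $y$, then $d(x^\ell)\ge\frac12$ and $|x^\ell-y|\le C$. So $w_\ell(x)=u(x^\ell)\ge cm(y)$ by (2.3). We can therefore fix a universal $a\in(0,1]$ such that, for all such $Y$ and $\ell$,
$$
b\le w_\ell\qquad\text{in }\Sigma_\ell\setminus\Omega. \tag{4.2}
$$

We measure the failure of monotonicity near $y$ by
$$
\mathcal D_\ell(y)=\int_{\{|x'-y'|<1/2,\ 0<t<5\}}t\,\big(a\,m(y)\,t-w_\ell\big)_+\,dx .
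$$

**Lemma 9.** *There are universal constants $\varepsilon_0,C_*>0$ and a universal finite set $\Lambda\subset[\frac12,4]$ with the following property. Let $\Omega$ be $M$-flat, $u\not\equiv0$, $y\in B_M$ and $1\le d(y)<2$. Suppose $\mathcal D_\ell(y)\le\varepsilon_0m(y)$ for all $\ell\in\Lambda$. Then $\partial_eu(y)>0$ whenever $|e-e_n|\le\varepsilon_0$, and at $y$ we have*
$$
u+d^{2s}f(u)\le C_*m,\qquad d^{2s}V\le C_* . \tag{4.3}
$$

*Proof.* By (2.3) and connectedness, $m>0$. Normalize $m(y)=1$.

First take $\ell=4$. On $B_{1/8}(y)$ we have $1\le t<5$, so
$$
\int_{B_{1/8}(y)}(a-w_\ell)_+\le\varepsilon_0 .
$$
For small $h$, the function $v_h(x)=u(x^\ell+h)$ solves $Av_h=f(v_h)$ in $B_{1/8}(y)$. Since $m(y^\ell)\le C$, estimate (3.1) gives $\|v_h-v_0\|_{L^1(B_{1/8}(y))}\le C|h|^{s_0}$.

Apply Lemma 7 at scale $\frac14$ around $y$, after dividing by a universal constant. If $\varepsilon_0$ and $\rho_1$ are small, we get
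$$
u(x)\le u(x^\ell+h)\qquad\text{for all }x\in B_{1/16}(y),\ |h|\le\rho_1 .
$$
By monotonicity of $f$ and $f'$, the same inequality holds for $f(u)$ and for $V$. Averaging in $h$ and using (2.4) gives $u+f(u)+V\le C$ in $B_{1/16}(y)$. This proves (4.3). By (2.7), $\|u\|_{C^{1,\alpha}(B_{1/32}(y))}\le C$.

Fix a universal $\rho<1/300$ such that $\nabla u$ oscillates by at most $a/8$ in $B_{9\rho}(y)$. Let
$$
\Lambda=\{4\}\cup\big(\rho\mathbb Z\cap[\tfrac12,4]\big),
$$
and choose $\ell\in\Lambda$ with $2\rho\le\ell-y_n\le3\rho$. On $B_\rho(y)$ we have $\rho\le t\le4\rho$. If $\varepsilon_0<a\rho^2|B_\rho|/2$, the bound on $\mathcal D_\ell(y)$ gives a point $x\in B_\rho(y)$ with
$$
u(x+2te_n)-u(x)\ge at/2 .
$$
So $\partial_nu\ge a/4$ somewhere in $B_{9\rho}(y)$, and hence $\partial_nu(y)\ge a/8$. Since $|\nabla u(y)|\le C$, the lemma follows after decreasing $\varepsilon_0$. ∎

Now let $\Omega$ be any bounded $C^1$ domain, and let $u\not\equiv0$. Fix $\rho_0>0$ such that $|\nu(p)-\nu(p')|\le\varepsilon_0$ whenever $|p-p'|\le2\rho_0$.

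Call $x\in\Omega$ **good** if (4.3) holds at $x$ and $\partial_{\nu(p)}u(x)>0$ for all $p\in\partial\Omega\cap B_{\rho_0}(x)$. Otherwise call $x$ **bad**.

Consider the set of bad points with $2^{-j}\le d<2^{1-j}$. Choose one of its points in each dyadic cube of side $2^{-j}$ that meets it. Let $Y_j$ be the set of chosen points, and put
$$
S_j=\sum_{y\in Y_j}d(y)^{n-2s}m(y)^2 .
$$

**Proposition 10.** *There is a universal $C$ such that, for every $M\ge M_0$ and all $j\ge j_0(M,\Omega,s_0)$,*
$$
S_j\le CM^{-s_0}\sum_{i\ge j-3}S_i .
$$

*Proof.* Fix $p\in\partial\Omega$. Move $p$ to the origin, rotate $\nu(p)$ to $e_n$, and dilate by $2^j$. For large $j$ we have $10M2^{-j}\le\rho_0$, and the new domain is $M$-flat. We keep the same names for the transformed objects.

Let $Y=Y_j\cap B_M$. Its points are bad, so Lemma 9 gives
$$
\varepsilon_0m(y)\le\sum_{\ell\in\Lambda}\mathcal D_\ell(y)\qquad\text{for all }y\in Y. \tag{4.4}
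$$

*Step 1: the reflection inequality.* Fix $\ell\in\Lambda$ and let $b$ be as in (4.1). Put
$$
z=b-w_\ell,\qquad\zeta=z_+1_{\Sigma_\ell}.
$$
The function $z\in H^s$ is odd under the reflection, so $z_\pm1_{\Sigma_\ell}\in H^s$; see [JW] for such antisymmetric test functions. By (4.2), $\zeta\in H^s_0(\Omega)$. Take $\eta\in C_c^\infty(B_{3M})$ with $0\le\eta\le1$, $\eta=1$ on $B_{2M}$, and $|\nabla\eta|\le2/M$.

In $\Sigma_\ell\cap\Omega\cap B_{4M}$ we have $0<t<5$ and $x^\ell\in\Omega$. There $Aw_\ell\ge Vw_\ell$ by convexity, and $Vb\ge0$. Hence
$$
\mathcal E(z,\zeta\eta^2)\le\int V\zeta^2\eta^2+\int\zeta\eta^2Ab .
$$
Next, $(z-\zeta)\zeta=0$, and $K(x-\tilde x)\ge K(x^\ell-\tilde x)$ for $x,\tilde x\in\Sigma_\ell$. Since $z$ is odd,
$$
\begin{aligned}
\mathcal E(z-\zeta,\zeta\eta^2)&=\iint_{\Sigma_\ell\times\Sigma_\ell}(\zeta\eta^2)(x)\Big[\zeta(\tilde x)K(x^\ell-\tilde x)+z_-(\tilde x)\big(K(x-\tilde x)-K(x^\ell-\tilde x)\big)\Big]\\
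&\ge\iint(\zeta\eta^2)(x)\,\zeta(\tilde x)K(x^\ell-\tilde x).
\end{aligned}
$$
Combining these inequalities with (2.5) and stability, we get
$$
\int\zeta\eta^2(-Ab)\le\mathcal C(\zeta,\eta)-\iint(\zeta\eta^2)(x)\,\zeta(\tilde x)K(x^\ell-\tilde x).
$$

By Lemma 8, the left side is at least $a\sum_{y\in Y}m(y)\mathcal D_\ell(y)$.

On the right, the part of $\mathcal C(\zeta,\eta)$ coming from $B_{4M}\times B_{4M}$ is at most $CM^{-2s}\int_{B_{4M}}\zeta^2$. For $s=1$, this bounds all of $\mathcal C(\zeta,\eta)$. For $x\in\operatorname{supp}(\zeta\eta)$ and $|\tilde x|>4M$, we have $\zeta(\tilde x)\le u(\tilde x)$ and $|x-x^\ell|\le10$. The latter gives
$$
K(x-\tilde x)-K(x^\ell-\tilde x)\le CM^{-1}K(\tilde x).
$$
With $\mathcal T=\int_{|x|>4M}uK$, we conclude that
$$
\sum_{y\in Y}m(y)\mathcal D_\ell(y)\le CM^{-s_0}\Big(\int_{B_{4M}}\zeta^2+\mathcal T\int_{B_{3M}}\zeta\Big). \tag{4.5}
$$

*Step 2: the error is carried by bad points.* Let $Y'=B_{5M}\cap\bigcup_{i\ge j-3}Y_i$. Its points satisfy $d<16$. For $y\in Y'$, put
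$$
g_y=\big(m(y)+u\,1_{\{d\ge d(y)/2\}}\big)1_{B_{C_4d(y)}(y)},
$$
where $C_4$ is a large universal constant. We claim that
$$
\zeta\le C\sup_{y\in Y'}g_y\qquad\text{in }B_{4M}. \tag{4.6}
$$
In $\Sigma_\ell$ we have $\zeta\le b+u1_{\{w_\ell<0\}}$. The term $b$ satisfies the required bound because its summands have bounded overlap.

Suppose then that $x\in\Sigma_\ell\cap B_{4M}$ and $w_\ell(x)<0$. The vertical segment $[x,x^\ell]$ lies in $\Omega\cap\{d<16\}$. It contains a bad point, because $\partial_nu>0$ at its good points. There are two cases.

- *The point $x$ is bad.* Let $y\in Y'$ be the point chosen in the dyadic cube of $x$ at the scale of $d(x)$. Then $u(x)\le g_y(x)$.
- *The point $x$ is good.* Let $x_1$ be the lowest point in the closure of the set of bad points of the segment. By monotonicity on $[x,x_1]$ and continuity, $u(x)\le u(x_1)\le C_*m(x_1)$. Pick a bad point $x_2$ on the segment close to $x_1$. Then $u(x)\le Cm(x_2)$, and $|x-x_2|\le2d(x_2)$ by flatness. Let $y\in Y'$ be the point chosen in the dyadic cube of $x_2$. By (2.3), $m(y)\asymp m(x_2)$, so $u(x)\le Cg_y(x)$.

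This proves (4.6).

By (2.3), (3.1) and a covering argument,
$$
\int g_y^2\le Cd(y)^nm(y)^2,\qquad\int g_y\le Cd(y)^nm(y).
$$
If $g_y$ does not vanish on $B_{3M}$, then $|y|\le\frac72M$. In that case the definition of $m$ gives $\mathcal T\le Cd(y)^{-2s}m(y)$. Insert these bounds into (4.5), sum over $\ell\in\Lambda$, and use (4.4). The result is
$$
\sum_{y\in Y}d(y)^{n-2s}m(y)^2\le CM^{-s_0}\sum_{y\in Y'}d(y)^{n-2s}m(y)^2 .
$$

This inequality is invariant under dilations. Return to the original variables and sum over $p$ in a maximal $M2^{-j-1}$-separated subset of $\partial\Omega$. The balls $B_{M2^{-j}}(p)$ cover $Y_j$. The overlap of the balls $B_{5M2^{-j}}(p)$ is bounded in terms of $n$ only. ∎

## 5. Proof of Theorem 1

From now on constants may depend on $\Omega$ and $s_0$. We may assume $u\not\equiv0$. Fix $x_0\in\Omega$ and put $m_0=m(x_0)$. Harnack chains and (2.3) give $N=N(\Omega,s_0)$ such that
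$$
C^{-1}d^Nm_0\le m\le Cd^{-N}m_0\ \text{ in }\Omega,\qquad0<m_0\le C\|u\|_{L^1}. \tag{5.1}
$$

**Step 1: qualitative decay.** We show that
$$
S_j\le C_u2^{-sj}\qquad\text{for large }j, \tag{5.2}
$$
where $C_u$ may depend on $u$, $f$ and $s$. The argument is a domain variation in the style of Savaré [S].

Take a smooth, compactly supported vector field $X$ with $X\cdot\nu\ge2$ on $\partial\Omega$, and put $u_r(x)=u(x-rX(x))$. For small $r$, the function $u_r$ vanishes on $\{d<r\}$, which includes the exterior of $\Omega$.

A change of variables gives $\mathcal E(u_r)\le(1+Cr)\mathcal E(u)$. Interpolation between $L^2$ and $H^1$ gives $\|u_r-u\|_{L^2}\le C_ur^s$. Hence
$$
\mathcal E(u_r-u)=\mathcal E(u_r)-\mathcal E(u)-2\int_\Omega f(u)(u_r-u)\le C_ur^s .
$$
The function $u_r-u$ vanishes on a fixed fraction of every ball $B_{2r}(p)$ with $p\in\partial\Omega$. Poincaré's inequality on these balls yields
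$$
\int_{\{d<r\}}u^2\le C_ur^{2s}\mathcal E(u_r-u)\le C_ur^{3s}.
$$
By (2.3), $S_j\le C2^{2sj}\int_{\{d<3\cdot2^{-j}\}}u^2$. This proves (5.2).

**Step 2: there are no bad points near the boundary.** Let $\theta=n+2N+1$. For $J\in\mathbb N$, put $W_j=2^{s_0j+\theta\min\{j,J\}}$. Then
$$
\sum_{i\ge j-3}\frac{W_j}{W_i}\le C8^\theta,
$$
uniformly in $J$. We fix $M=M(\Omega,s_0)$ so large that Proposition 10 gives
$$
W_jS_j\le\tfrac12\sup_{i\ge j_0-3}W_iS_i\qquad\text{for all }j\ge j_0 .
$$
The supremum is finite by (5.2). It is therefore attained for some $i\in\{j_0-3,j_0-2,j_0-1\}$. By (5.1) it is at most $Cm_0^2$, with $C$ independent of $J$ and $C_u$. Letting $J\to\infty$ gives
$$
S_j\le C2^{-\theta j}m_0^2\qquad\text{for all }j\ge j_0 .
$$
On the other hand, if $Y_j\ne\emptyset$, then (5.1) gives $S_j\ge c\,2^{-(n+2N)j}m_0^2$. So $Y_j=\emptyset$ for all $j\ge j_1(\Omega,s_0)$. In other words, every point with $d<2^{-j_1}$ is good. This proves the last assertion of the theorem.

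**Step 3: proof of (1.4).** Take $\delta_0$ small. Let $x\in\Omega$ with $d(x)<\delta_0$, let $p$ be a nearest boundary point, and put $\bar x=x+\delta_0\nu(p)$. The segment $[x,\bar x]$ consists of good points within distance $\rho_0$ of $p$, and $d(\bar x)\ge\delta_0/2$. Thus $u(x)\le u(\bar x)$. By (4.3) at $\bar x$, (5.1), and monotonicity of $f$ and $f'$,
$$
u(x)+f(u(x))\le Cm_0,\qquad V(x)\le C .
$$
This proves (1.4). Together with (5.1), it also gives
$$
\|u\|_{L^1}\le Cm_0. \tag{5.3}
$$

**Step 4: proof of (1.5).** Normalize $\|u\|_{L^1}=1$. Use (1.4) near the boundary. On a finite cover of $\{d\ge\delta_0\}$, use (2.4), Lemma 4 and Lemma 6. We obtain
$$
\mathcal E(u)=\int_\Omega f(u)u\le C,\qquad\int_\Omega(u^2+V)\le C,
$$
and
$$
f(u)\le C(1+V)+(1-c_0)uV\qquad\text{in }\Omega .
$$
Let $0<\gamma\le1$ and $\kappa_\gamma=(1+\gamma/2)^2/(1+\gamma)$. By Cauchy–Schwarz,
$$
(t_1^{1+\gamma/2}-t_2^{1+\gamma/2})^2\le\kappa_\gamma(t_1-t_2)(t_1^{1+\gamma}-t_2^{1+\gamma})\qquad\text{for }t_1,t_2\ge0 .
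$$
Stability therefore gives
$$
\int Vu^{2+\gamma}\le\mathcal E(u^{1+\gamma/2})\le\kappa_\gamma\mathcal E(u,u^{1+\gamma})=\kappa_\gamma\int f(u)u^{1+\gamma}.
$$
Choose $\gamma$ with $(1-c_0)\kappa_\gamma<1$. Multiply the pointwise bound for $f(u)$ by $u^{1+\gamma}$, integrate, and absorb the last term. Since $\int Vu^2\le\mathcal E(u)$, this gives
$$
\int_\Omega f(u)u^{1+\gamma}\le C\int_\Omega(1+V)(1+u^2)\le C .\qquad∎
$$

## 6. Extremal solutions

**Proof of Corollary 2.** For (a), apply Theorem 1 to the minimal solutions. Their $L^1$ norms are at most $\|u_s^*\|_{L^1}$, so we may let $\lambda\uparrow\lambda_s^*$.

For (b) we use the following interior estimate, from [CFRS, Theorem 1.2] for $s=1$ and [X, Theorem 1.1] for $s<1$.

> Assume (D), and let $f\in C^1(\mathbb R)$ be nonnegative and convex. Every locally bounded solution of $(-\Delta)^su=f(u)$ in $B_2$ that is stable in $B_2$ satisfies
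> $$\|u\|_{L^\infty(B_1)}\le C(n,s)\int_{\mathbb R^n}\frac{|u(x)|}{1+|x|^{n+2s}}\,dx .$$

If $u\not\equiv0$, then $u$ has a positive lower bound on each ball compactly contained in $\Omega$. We may modify $f$ below that bound so that it becomes nonnegative, convex and $C^1$ on $\mathbb R$. The interior estimate then controls $u$ on $\{d\ge\delta_0\}$, and (1.4) controls it on the rest of $\Omega$. The statement about $u_s^*$ follows as in (a). ∎

**Proof of Theorem 3.** We write $\mathcal E_s$ to show the dependence on $s$, and take $s\ge s_0=\frac12$.

*Lower bound for $\lambda_s^*$.* Let $0<\lambda<\lambda'<\lambda_1^*$, and let $U\in C^{2,\alpha}(\overline\Omega)$ be the minimal solution for $s=1$ and parameter $\lambda'$. Choose $\varepsilon>0$ with
$$
\lambda f(U+\varepsilon)\le\lambda'f(U)-\varepsilon\qquad\text{in }\Omega .
$$
Extend $U$ to a function in $C_c^{2,\alpha}(\mathbb R^n)$ with $U\ge-\varepsilon$. As $s\to1$, $(-\Delta)^sU\to-\Delta U$ uniformly. So for $s$ near $1$, the function $U+\varepsilon$ is a bounded nonnegative supersolution for the parameter $\lambda$. Monotone iteration gives $\lambda_s^*\ge\lambda$. Hence $\liminf_{s\to1}\lambda_s^*\ge\lambda_1^*$.

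*Uniform bounds.* Let $u$ be a minimal solution with parameter $\lambda$, and let $\iota$ be its infimum on $B_{d(x_0)/8}(x_0)$. By (2.3), (2.4) and (5.3),
$$
\lambda f(\iota)\le Cm_0\le C\iota,\qquad\|u\|_{L^1}\le C\iota .
$$
By (1.3), it follows that $\lambda_s^*\le C$, and that $\|u\|_{L^1}\le C$ when $\lambda\ge\lambda_1^*/2$. These constants may depend on $f$. Theorem 1 now gives, for $s$ near $1$,
$$
\|u_s^*\|_{H^s}^2+\int_\Omega f(u_s^*)(u_s^*)^{1+\gamma}\le C. \tag{6.1}
$$
Weak and monotone convergence along the minimal branch also give
$$
\mathcal E_s(u_s^*,\varphi)=\lambda_s^*\int_\Omega f(u_s^*)\varphi\qquad\text{for all }\varphi\in H^s_0(\Omega).
$$

*Identification of the limit.* Let $s_k\uparrow1$, and write $u_k=u_{s_k}^*$ and $\lambda_k=\lambda_{s_k}^*$. Along a subsequence, $\lambda_k\to\bar\lambda\ge\lambda_1^*$, and $u_k\to u$ in $L^2$ and almost everywhere.

By (6.1), $|\xi|^{s_k}\hat u_k\rightharpoonup|\xi|\hat u$ in $L^2$, so $u\in H_0^1(\Omega)$. For $\varphi\in H^1(\mathbb R^n)$, we have $|\xi|^{s_k}\hat\varphi\to|\xi|\hat\varphi$ strongly in $L^2$. This gives the demi-convergence of [F]:
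$$
\mathcal E_{s_k}(\varphi,u_k)\to\mathcal E_1(\varphi,u). \tag{6.2}
$$
Also by (6.1), the functions $f(u_k)(1+u_k)$ are uniformly integrable. Hence $f(u_k)\to f(u)$ and $f(u_k)u_k\to f(u)u$ in $L^1(\Omega)$.

Thus $u$ is a weak solution of $-\Delta u=\bar\lambda f(u)$. There is no weak solution for a parameter above $\lambda_1^*$ [BCMR], and $u_1^*$ is the only weak solution at $\lambda_1^*$ [M]. So $\bar\lambda=\lambda_1^*$ and $u=u_1^*$.

*Convergence in energy.* Following [F], test with the difference:
$$
\mathcal E_{s_k}(u_k-u)=\lambda_k\int_\Omega f(u_k)(u_k-u)-\mathcal E_{s_k}(u,u_k-u).
$$
The last term tends to $0$ by (6.2). We have $\int f(u_k)u_k\to\int f(u)u$, while Fatou's lemma gives $\liminf\int f(u_k)u\ge\int f(u)u$. So the first term has nonpositive upper limit, and $\mathcal E_{s_k}(u_k-u)\to0$. The limit does not depend on the subsequence, which proves the theorem. ∎
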